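# Symplectic isotopy of rational plane curves with nodes and cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a rational symplectic curve in the complex projective plane whose singularities are positive nodes and ordinary cusps is symplectically isotopic to an algebraic curve. There is no restriction on the degree or on the number of cusps, and these two numbers determine the isotopy class.

## 1. Introduction

### 1.1. Motivation

The isotopy problem for singular plane curves asks which symplectic curves in $\mathbb P^2$ can be deformed to algebraic ones without changing their singularities, see Auroux [1]. The basic case is that of nodes and ordinary cusps.

The answer is positive, for instance, for smooth curves of degree at most 17 (Siebert and Tian [16]) and for irreducible nodal curves of genus at most 4 (Shevchishin [15]). In the presence of cusps it is negative in general, see Moishezon [14] and Auroux, Donaldson, and Katzarkov [2].

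In genus zero, Barraud [3] settled the nodal case. Francisco [6] extended his theorem to rational curves of degree $d$ with $\kappa<d$ cusps; the statement is reproduced in [1]. Rational curves of degree at most 7 with unibranch singularities were treated by Golla and Starkston [8] and by Golla and Kütle [7].

A rational algebraic curve can have as many as $\frac32(d-2)$ cusps. The extremal curves are the duals of generic rational curves, and their complements have nonabelian fundamental groups, see Zariski [18]. From degree six on, they lie outside Francisco's range. In this paper we solve the problem in genus zero for any number of cusps. We make no claim about positive genus.

### 1.2. Plücker spheres

Let $\omega$ be the Fubini–Study form on $\mathbb P^2$.

**1.2.1. Definition.** A *Plücker sphere* is the image $C$ of a smooth map $S^2\to\mathbb P^2$ which is a symplectic embedding away from finitely many points, subject to the following condition. Each singular point of $C$ has a smooth chart with values in $\mathbb C^2$, whose complex structure is tamed by $\omega$, in which $C$ is either a *node* $xy=0$ with two immersed branches, or a *cusp* $z\mapsto(z^2,z^3)$.

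An *isotopy* is a smooth family of Plücker spheres, with the charts at the singular points varying smoothly.

An isotopy extends to an ambient smooth isotopy. Hence it preserves the topology of the complement.

### 1.3. Principal results

**1.3.1. Theorem.** *Every Plücker sphere is isotopic to a complex algebraic curve.*

**1.3.2. Theorem.** *Two Plücker spheres are isotopic if and only if they have the same degree and the same number of cusps.*

Both theorems are proved in Section 5.3.

The dual of a generic rational curve of degree $n\ge3$ has degree $2n-2$ and $3n-6$ cusps. By [18], the fundamental group of its complement is the braid group of the sphere on $n$ strings. This gives the following.

**1.3.3. Corollary.** *If $C$ is a Plücker sphere of degree $2n-2$ with $3n-6$ cusps, $n\ge 3$, then $\pi_1(\mathbb P^2\smallsetminus C)$ is the braid group of the sphere on $n$ strings.* ∎

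As in Gromov [9] and in [3], [6], we make the curve pseudoholomorphic and deform the almost complex structure to the standard one. The difficulty is compactness, since cusps may collide and disappear into the constant components of a limit stable map.

We leave the cusps free and impose only ordinary point constraints. The loss of cusps is measured by a local *defect*. For algebraic curves, this is the classical multiplicity of a pencil of lines in the limit of the dual curves. The new ingredient is Proposition 4.2.1, which shows that a small defect forces the branches of the limit curve into special position.

### 1.4. Contents of the paper

In §2 we collect the facts about pseudoholomorphic spheres that we need and prove that deformations are unobstructed. In §3 we treat algebraic curves. This material is essentially classical, and proofs are included for completeness. The central part is §4, where we analyze degenerations. In §5 we count dimensions and prove the two theorems.

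## 2. Pseudoholomorphic spheres

All almost complex structures on $\mathbb P^2$ are smooth and tamed by $\omega$. The standard one is denoted by $J_{\rm st}$. Dimensions are complex unless they are called real.

### 2.1. Notation

A *$J$-sphere* is a nonconstant $J$-holomorphic map $u\colon\mathbb P^1\to\mathbb P^2$. We use freely the factorization through a simple sphere, positivity of intersections, the adjunction formula, and Gromov compactness, see [13].

A chart centered at $y\in\mathbb P^2$ is *adapted* if $J(y)=i$ in this chart. There, a germ with $u(0)=y$ satisfies
$$\bar\partial u=A(u)\,\overline{\partial u},\qquad A(0)=0 .$$
It has an expansion $u=az^m+O(|z|^{m+1})$ with $a\ne0$. We call $m$ the *order* of the point and $\mathbb Ca$ its *tangent direction*. The point is *critical* if $m\ge2$.

If $m=2$, then $\bar\partial u=O(|z|^3)$, and hence
$$u(z)=az^2+bz^3+O(|z|^4).\tag{2.1}$$
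The point is an *ordinary cusp* if $a\wedge b\ne0$.

For a $J$-sphere of degree $e$, put
$$k(u)=\sum(m-1),\qquad w(u)=3e-2-k(u),$$
the sum running over all critical points.

### 2.2. Pencils of lines

A *line* is a $J$-sphere of degree one. Lines are embedded. There is a unique line through two given points, and a unique line through a given point with a given tangent direction. The lines through a point $o$ are the fibers of a submersion $\pi_o\colon\mathbb P^2\smallsetminus o\to\mathbb P^1$, which depends smoothly on $o$ and $J$. For all this, see [9] and [17].

Suppose that $u$ is not contained in a line through $o$. The local degree of $\pi_o\circ u$ at a point is the intersection index of $u$ with the corresponding line, so it is positive. Thus $\pi_o\circ u$ is open and discrete, hence a topological branched covering. At a point of order $m$ the local degree is at least $m$, with equality exactly when the line is not tangent to $u$.

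**2.2.1. Lemma.** *A simple $J$-sphere of degree $e\ge2$ has $k(u)\le2e-4$, so that $w(u)\ge4$. A line has $w=1$.*

*Proof.* Let $T_1$ be the tangent line at a noncritical point $z_1$. It meets the curve in a finite set. The points whose tangent line passes through a given point $o$ form a nowhere dense set, since otherwise $\pi_o\circ u$ would be constant on an open set.

Hence the tangent line at some noncritical point $z_2$ meets $T_1$ at a point $o$ off the curve. The covering $\pi_o\circ u$ has $2e-2$ ramification points, counted with multiplicity. The critical points account for at least $k(u)$ of them, and $z_1,z_2$ for at least two more. ∎

### 2.3. Plücker $J$-spheres

A simple $J$-sphere is called *Plücker* if its image has only transversal double points and ordinary cusps.

Every Plücker sphere in the sense of Definition 1.2.1 is a Plücker $J$-sphere for some $J$. To see this, take the complex structures of the given charts near the singular points, extend them along $C$ so as to preserve $TC$, and then extend them to $\mathbb P^2$. The spaces of choices are contractible. In the other direction we have the following lemma.

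**2.3.1. Lemma.** *Let $u_t$, $t\in[0,1]$, be a smooth family of Plücker $J_t$-spheres with a constant number of cusps. Assume that $J_0$ and $J_1$ are integrable near the singular points of $u_0$ and $u_1$, respectively. Then $u_0$ and $u_1$ are isotopic.*

*Proof.* At a node, take an adapted chart in which the two branches are the axes.

At a cusp, (2.1) gives a family of adapted charts in which
$$u_t=(z^2,z^3)+R_t,\qquad |R_t|\le K|z|^4,\qquad |dR_t|\le K|z|^3 .$$
The charts and the coordinate $z$ can be chosen so that $R_0=R_1=0$. Multiply $R_t$ by a cutoff function equal to $0$ for $|z|\le\rho/2$ and to $1$ for $|z|\ge\rho$. The estimates survive, with a new constant $K$ independent of $\rho$.

On a disc whose radius is independent of $\rho$, the new map is a symplectic immersion away from $0$. It is also injective there. Indeed, if $z\ne z'$ have the same image and $|z'|\le|z|=s$, then
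$$|z+z'|\le Ks^3,\qquad |z^2+z'(z+z')|\le Ks^3,$$
which is impossible for small $s$. Finally, for small $\rho$ the modified part does not meet the rest of the curve. ∎

From now on we fix the degree $d\ge2$ (for lines, see [9]) and the number of cusps $\kappa$. Put
$$N=3d-1-\kappa .$$
The next statement is a case of automatic transversality, cf. [9], [11], [4].

**2.3.2. Proposition.** *Let $J_t$ be a smooth family, and let $u$ be a Plücker $J_{t_0}$-sphere of degree $d$ with $\kappa$ cusps. Let $y_1,\dots,y_N$ be distinct noncritical points of $u$. Near this datum, the space of $J_t$-spheres with $\kappa$ critical points and $N$ marked points, modulo reparametrization, is a manifold consisting of Plücker spheres. The map*
$$(t,u,y_1,\dots,y_N)\mapsto\bigl(t,u(y_1),\dots,u(y_N)\bigr)$$
*is a local diffeomorphism.*

*Proof.* Let $D$ be the linearized Cauchy–Riemann operator on $E=u^*T\mathbb P^2$. By [12], the image of $du$ extends to a $D$-invariant line subbundle of degree $2+\kappa$, and $D(du(X))=du(\bar\partial X)$.

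The quotient bundle $\mathcal N$ has degree $N-1$ and carries a real linear Cauchy–Riemann operator. On a line bundle of degree $\ge-1$ over the sphere, such an operator is surjective, and its nonzero solutions have only positive zeros [11]. In particular, $D$ is surjective, with kernel of real dimension $2(3d+2)$.

Regard the cusps $z_i$ and the points $y_l$ as unknowns. Impose the equations $du(z_i)=0$ and fix the values $u(y_l)$. The real index of this system is
$$2(3d+2+\kappa+N-2\kappa-2N)=6 .$$
So it suffices to show that every element $(\xi,\dot z_i,\dot y_l)$ of its kernel is a reparametrization.

The normal component of $\xi$ vanishes at $N>\deg\mathcal N$ points, hence identically. Thus $\xi=du(X)$, where $X$ is a meromorphic vector field with at most simple poles at the $z_i$. Near $z_i=0$, write $X=(\alpha z^{-1}+\beta+\cdots)\,\partial_z$. By (2.1),
$$\xi=2\alpha a+(3\alpha b+2\beta a)z+O(|z|^2).$$
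The linearization of $du(z_i)=0$ therefore reads
$$3\alpha b+2(\beta+\dot z_i)a=0 .$$
Since $a\wedge b\ne0$, we get $\alpha=0$ and $\dot z_i=-\beta$. Hence $X$ is holomorphic, $\dot z_i=-X(z_i)$, and $\dot y_l=-X(y_l)$, as required.

The nodes and the inequalities $a\wedge b\neq0$ persist under small deformations. By the adjunction formula, no other singular points appear. ∎

## 3. Algebraic curves

In this section $J=J_{\rm st}$. Let $V(e,k)$ be the variety of irreducible rational curves of degree $e$ whose normalization $u$ has $k(u)=k$. Let $V^\circ(e,k)$ be the subset of Plücker curves. By Proposition 2.3.2, the latter is empty or of pure dimension $3e-1-k$.

### 3.1. The dimension bound

The following argument goes back to Severi and Zariski, cf. [10].

**3.1.1. Lemma.** *One has $\dim V(e,k)\le3e-1-k$. The complement of $V^\circ(e,k)$ in $V(e,k)$ has dimension strictly less than $3e-1-k$.*

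*Proof.* We may assume that $e\ge2$. Take an irreducible subvariety. Near its general point, it is smooth and equisingular and has a simultaneous normalization.

A tangent vector defines a section $\eta$ of the normal line bundle $\mathcal N$, which has degree $w=3e-2-k\ge4$. If $\eta=0$, the variation of the equation vanishes on the curve, so the vector is zero. Hence the dimension is at most $w+1$.

Assume that equality holds, so that all sections of $\mathcal N$ occur. At a point of order $m\geq2$, write the family as
$$x=x_0+z^m,\qquad y=y_0+c_mz^m+c_{m+1}z^{m+1}+\cdots .$$
Then
$$\eta=\dot y_0-\dot x_0\,\frac{dy}{dx}+O(z^m).$$
If $m\ge3$, the $2$-jets of these sections span at most two dimensions. If $m=2$ and $c_3=0$, their $1$-jets span one dimension. Both are impossible. So all critical points are ordinary cusps, and a cusp has zero velocity whenever $\eta$ vanishes there to order two.

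Three degenerate possibilities remain.

- Another branch passes through a cusp. Then a double zero of $\eta$ at the cusp forces a zero on that branch.
- Two smooth branches are tangent. Then a zero on one forces a zero on the other.
- Three pairwise transversal branches meet. Then zeros on two force a zero on the third.

None of these implications holds for all sections of $\mathcal O(w)$ with $w\ge4$. Hence the general member is Plücker. ∎

### 3.2. Irreducibility

**3.2.1. Proposition** (cf. [18])**.** *The variety $V^\circ(d,\kappa)$ is irreducible or empty.*

*Proof.* First let $\kappa\le d-2$. Parametrize a curve by a three-dimensional space $U$ of polynomials of degree $\le d$, with the cusps at $z_1,\dots,z_\kappa\in\mathbb C$. The pairs $(z,U)$ form a variety of pure dimension $N+3-8=3d-6-\kappa$.

There are unique numbers $\lambda_i$ such that $U$ is contained in
$$W=\{f\mid\deg f\le d,\ f'(z_i)=\lambda_if(z_i)\text{ for all }i\}.$$
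Write $\dim W=r+1$ and $r=d-\kappa+h$, where $h\ge0$. The pairs with $h=0$ form an open subset of a Grassmann bundle over an open subset of the $(z,\lambda)$-space. It suffices to show that the pairs with $h>0$ have smaller dimension.

Eisenbud and Harris [5, Theorem 2.3] proved that Schubert varieties of linear series on $\mathbb P^1$, defined by vanishing conditions at distinct points, intersect in the expected codimension. Each $z_i$ imposes on $W$ a Schubert condition of codimension $r$. So, for fixed $z$, the pairs $U\subset W$ depend on at most
$$(r+1)(d-r)-r\kappa+3(r-2)=3d-6-2\kappa-h(r-2)$$
parameters. If $h>0$, then $r\ge3$. After adding the $\kappa$ parameters $z_i$, we still get less than $3d-6-\kappa$.

Now let $\kappa>d-2$. By the Riemann–Hurwitz formula and biduality, the dual curve lies in $V(d^*,\kappa^*)$, where
$$d^*=2d-2-\kappa,\qquad \kappa^*=2d^*-2-d .$$
One has $\kappa^*\le d^*-2$ and $3d^*-1-\kappa^*=N$. By Lemma 3.1.1, duality maps each component of $V^\circ(d,\kappa)$ birationally onto a component of $V^\circ(d^*,\kappa^*)$. The latter variety is irreducible, and duality is injective. ∎

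## 4. Degenerations

Throughout this section, $J_n\to J$ smoothly, and $u_n$ are Plücker $J_n$-spheres of degree $d$ with $\kappa$ cusps. We assume that they converge to a stable map $f\colon\Sigma\to\mathbb P^2$ without marked points. We pass to subsequences whenever convenient.

### 4.1. Junctions and their defects

A *junction* of $f$ is either a node of $\Sigma$ joining two nonconstant components, or a maximal connected union of constant components. A junction $x$ is mapped to a point $y$. It meets the nonconstant components at $r=r_x\ge2$ points $\zeta_1,\dots,\zeta_r$. The germs of $f$ at these points are the *branches* of $x$. Let $m_1,\dots,m_r$ be their orders.

Choose small discs $D_i$ about the $\zeta_i$. For large $n$, their boundaries correspond to circles bounding a connected planar domain $R_n$ in the source of $u_n$. On compact subsets of $D_i\smallsetminus\zeta_i$ the maps $u_n$ converge smoothly to $f$, and the rest of $R_n$ is mapped close to $y$.

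We may assume that the number $\kappa_x$ of cusps in $R_n$ is constant. It does not depend on the choice of small discs.

**4.1.1. Definition.** The *defect* of the junction $x$ is
$$\delta_x=m_1+\dots+m_r+r-2-\kappa_x .$$

Let $o_n\to o\ne y$, and assume that the line $oy$ is not tangent to any branch of $x$. Use $J_n$ to define $\pi_{o_n}$. Choose the $D_i$ and $R_n$ as components of the preimages of one small disc in $\mathbb P^1$. Then $\pi_{o_n}\circ u_n$ maps $R_n$ properly onto this disc, with degree $\sum m_i$. Since $\chi(R_n)=2-r$,
$$\pi_{o_n}\circ u_n\ \text{ has exactly }\ \kappa_x+\delta_x\ \text{ ramification points in } R_n,\tag{4.1}$$
counted with multiplicity. Every cusp is a ramification point, so $\delta_x\ge0$.

The same argument with $r=1$ applies to a point of order $m$ on a nonconstant component that is not a node of $\Sigma$. It shows that at most $m-1$ cusps converge to such a point.

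Let $v_1,\dots,v_c$ be the distinct simple spheres underlying $f$, and let $M_j$ be the total multiplicity with which $v_j$ is covered.

**4.1.2. Lemma.** *One has*
$$N\ge1+\sum_jM_j\,w(v_j)+\sum_x\delta_x .$$

*Proof.* Let $f_1,\dots,f_q$ be the nonconstant components of $f$. Since $\Sigma$ is a tree, $\sum_x(r_x-1)=q-1$. By definition,
$$\kappa_x=\sum_i(m_i-1)+2(r_x-1)-\delta_x .$$
Adding the cusps that stay away from the junctions, we get
$$\kappa\le\sum_ak(f_a)+2(q-1)-\sum_x\delta_x .$$
If $f_a$ covers $v_j$ with degree $\mu$, then $k(f_a)+2=\mu\,(k(v_j)+2)$ by the Riemann–Hurwitz formula. Hence
$$\kappa\le\sum_jM_j\,(k(v_j)+2)-2-\sum_x\delta_x .$$
It remains to substitute this and $d=\sum M_j\deg v_j$ into $N=3d-1-\kappa$. ∎

### 4.2. Junctions of small defect

**4.2.1. Proposition.** *Let $x$ be a junction.*

1. *If two branches of $x$ have distinct tangent directions, then $\delta_x\ge1$.*
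2. *If all branches have order one and pairwise distinct tangent directions, then $\delta_x\ge2$.*
3. *If $x$ has exactly two branches, both of order one, and their intersection index is $2$, then $\delta_x\ge1$.*

*Proof.* (1) Trivialize the complex bundles $(T\mathbb P^2,J_n)$ near $y$ by a convergent sequence of frames. The tangent direction of $u_n$ becomes a continuous map $R_n\to\mathbb P^1$.

Surround the distinct tangent directions of the branches by disjoint closed discs. Take the $D_i$ so small that the directions of $f$ on $D_i$ lie well inside these discs. The connected image of $R_n$ meets at least two of the discs. So there is a noncritical point $z_n\in R_n$ whose direction lies outside all of them.

The points $z_n$ leave every compact subset of each $D_i\smallsetminus\zeta_i$. Hence $u_n(z_n)\to y$, and $z_n\in R_n$ for large $n$ however much the $D_i$ are shrunk. The tangent lines $T_n$ at $z_n$ converge to a line $T$ through $y$ which is not tangent to any branch.

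Choose $o_n\in T_n$ converging to a point $o\in T\smallsetminus y$. Then $z_n$ is a ramification point of $\pi_{o_n}\circ u_n$ other than a cusp. By (4.1), $\delta_x\ge1$.

(2) We complete $u_n|_{R_n}$ to a closed curve of degree $r$. Take an adapted chart at $y$ and dilate it by a large fixed factor. Let $B_s\subset\mathbb C^2$ be the ball of radius $s$. On $B_4$, the structure $J$ is now as close to $i$ as we wish. The branches are as $C^1$-close as we wish to $r$ distinct complex lines $L_1,\dots,L_r$ through the origin.

For large $n$, the structure $J_n$ is also close to $i$. The part of $u_n(R_n)$ in $B_3\smallsetminus B_1$ consists of $r$ disjoint annuli, $C^1$-close to the $L_i$.

Keep the surface unchanged in $B_2$. In $B_3\smallsetminus B_2$, interpolate between the annuli and the lines. Then continue it by the lines in $\mathbb P^2\smallsetminus B_3$, where $\mathbb P^2$ is now the projective closure of the chart. Since $R_n$ is planar, the result is a map $g\colon S^2\to\mathbb P^2$ of degree $r$. Outside $B_1$ it is an embedding with almost complex tangent planes, in the sense that they are close to complex lines.

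Extend $J_n|_{B_2}$ to a structure on $\mathbb P^2$ that is $C^0$-close to $J_{\rm st}$. Correct it near the embedded part of $g$ so that it preserves the tangent planes. The resulting structure $J'$ is still $C^0$-close to $J_{\rm st}$, hence tame, and $g$ is a simple $J'$-sphere.

By Lemma 2.2.1, $\kappa_x\le2r-4$. Therefore $\delta_x=2r-2-\kappa_x\ge2$.

(3) We use the relative adjunction formula, cf. [12]. Let $R$ be a proper pseudoholomorphic curve in a small ball about $y$, embedded near its boundary. Let $\nu$ be its number of double points, where two smooth branches count with their intersection index and an ordinary cusp counts as one.

A trivialization of $\det T\mathbb P^2$ over the ball determines a normal framing of $\partial R$. After the cusps are perturbed to nodes, the normal Euler number relative to this framing is $-\chi(R)$. So the self-linking number of the framed link $\partial R$ is $2\nu-\chi(R)$.

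For the two branches of $x$, this number is $2\cdot2-2=2$. The part of $u_n(R_n)$ in the ball is an annulus with an isotopic framed boundary, so it has $\nu=1$. All contributions to $\nu$ are positive. Hence $\kappa_x\le1$ and $\delta_x=2-\kappa_x\ge1$. ∎

### 4.3. Linked configurations

Next we record the conditions imposed on the limit in a form suited to counting parameters.

**4.3.1. Definition.** A *linked configuration* is a sequence $v_1,\dots,v_c$ of simple $J$-spheres with distinct images, together with a *link* $(a_j,b_j)$ for each $j\ge2$. Here $a_j$ is a point in the source of $v_j$, and $b_j$ is a point with the same image in the source of some $v_i$, $i<j$.

The *cost* of the link is the number of true statements among the following:

- (a) $b_j$ is critical, or coincides with $a_l$ or $b_l$ for some $l<j$;
- (b) $a_j$ is critical;
- (c) the tangent directions at $a_j$ and $b_j$ coincide;
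- (d) both (a) and (b) are false, and the two germs have intersection index at least $3$.

The *index* of the configuration is
$$\operatorname{ind}=\sum_j\bigl(w(v_j)+1\bigr)-(\text{total cost of the links}).$$

**4.3.2. Proposition.** *Unless $f$ is a single simple sphere, the spheres $v_1,\dots,v_c$ underlying $f$ can be ordered and linked so that $\operatorname{ind}\le N-1$.*

*Proof.* Root the tree $\Sigma$ at a nonconstant component, and start the list with the underlying simple sphere. Run through the junctions in order of their distance from the root.

At a junction $x$, the branch on the side of the root lies over a sphere that is already listed. Let $\beta_0$ be the corresponding point of that sphere. Suppose that the other branches lie over $s=s_x$ distinct spheres not yet listed. Append these to the list, and on each choose a point $\beta_1,\dots,\beta_s$ coming from a branch of $x$. Link each $\beta_i$, $i\geq1$, to some $\beta_{i'}$ with $i'<i$.

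At the end of the process, $\sum_xs_x=c-1$. Let $\gamma_x$ be the total cost of the links made at $x$. We claim that
$$\gamma_x+\delta_x\ge s_x .\tag{4.2}$$
This is clear if $s=0$. Otherwise, all links but the first satisfy (a), so $\gamma_x\ge s-1$. If $\delta_x=0$, the first link satisfies (c) by Proposition 4.2.1(1). This proves (4.2).

Summing over the junctions, we get
$$\operatorname{ind}\le1+\sum_jw(v_j)+\sum_x\delta_x .\tag{4.3}$$
If some $M_j\ge2$, the statement follows from Lemma 4.1.2, because $w(v_j)\ge1$.

Assume now that all $M_j=1$. Then there is at least one junction $x$. Its branches are exactly the germs at $\beta_0,\dots,\beta_s$, and $s\ge1$. It suffices to make (4.2) strict. There are three cases.

- If $\delta_x\ge2$, there is nothing to prove.
- Let $\delta_x=1$. By Proposition 4.2.1(2), either some $\beta_i$ is critical or two branches are tangent. A critical $\beta_0$ makes the first link satisfy (a). Any other critical $\beta_i$ makes its own link satisfy (b). If two branches are tangent, we link the later one to the earlier one and gain (c). In each case $\gamma_x\ge s$.
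- Let $\delta_x=0$. Then every link satisfies (c), so $\gamma_x\ge2s-1$. This suffices for $s\ge2$. For $s=1$, either (a) or (b) holds, or else (d) holds by Proposition 4.2.1(3). So $\gamma_x\ge2$.

Thus (4.3) is strict, and Lemma 4.1.2 completes the proof. ∎

## 5. Proof of Theorems 1.3.1 and 1.3.2

We call *exceptional* the following objects:

- linked configurations of index at most $N-1$;
- simple spheres of degree $d$ with $k\ge\kappa$ that are not Plücker spheres with exactly $\kappa$ cusps.

By Proposition 4.3.2 and Lemma 4.1.2, any limit as in §4 is either a Plücker sphere with $\kappa$ cusps or has the same image as an exceptional object. All objects are considered up to reparametrization.

### 5.1. The standard structure

**5.1.1. Lemma.** *For $J_{\rm st}$, the exceptional objects form countably many algebraic families of dimension at most $N-1$.*

*Proof.* For single spheres this is Lemma 3.1.1. For configurations, fix the first $j-1$ spheres and their links. We show that the triple $(v_j,a_j,b_j)$ depends on at most $w(v_j)+1-\text{cost}$ parameters.

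The point $b_j$ gives one parameter, or none if (a) holds. By Lemma 3.1.1, the pairs $(v_j,a_j)$ lie in a $PGL_3$-invariant family of dimension at most $w(v_j)+2$, or at most $w(v_j)+1$ if (b) holds.

The group $PGL_3$ is transitive on points, on flags, and on $2$-jets of smooth curves with nonzero curvature. These spaces have dimensions $2$, $3$, and $4$. Hence incidence at $b_j$ imposes two conditions, incidence with (c) imposes three, and incidence with (d) imposes four if the curvature is nonzero.

If (d) holds with zero curvature, we get only three conditions. However, distinct lines are not tangent, so one of the two curves is not a line. The corresponding point is then one of its finitely many flexes, which removes one more parameter. ∎

### 5.2. Generic paths

**5.2.1. Lemma.** *Let $J_t$, $t\in[0,1]$, be a generic smooth path with given ends. Then the exceptional objects for $0<t<1$ are parametrized by countably many manifolds of real dimension at most $2N-1$.*

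*Proof.* We use transversality for holomorphic jets, see [4] and [19]. In an adapted chart, a jet of a $J$-holomorphic germ is determined by the coefficients of the pure powers of $z$, and these coefficients are arbitrary. Consider the universal moduli space of tuples of simple spheres with distinct images and distinct marked points. The statement we need is that evaluation of jets of any fixed order at the marked points is a submersion.

We recall the reason. Near each marked point, take a local solution $\xi$ of $D\xi=0$ with a prescribed jet, and cut it off. Then $D\xi$ is supported in small annuli. These can be chosen embedded and disjoint from the rest of the configuration. So $D\xi$ is cancelled by a variation of $J$ vanishing near the images of the marked points. By the Sard–Smale theorem, independent conditions on jets therefore have the expected codimension for a generic path.

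Spheres of degree $e$ have expected dimension $3e-1$. Each marked point adds one. The conditions that we use have the following codimensions.

| Condition | Codimension |
|---|---|
| a marked point has order $m$ | $2(m-1)$ |
| two marked points have the same image | $2$ |
| in addition, the tangent directions coincide | $1$ |
| in addition, both have order one and the intersection index is $\ge3$ | $1$ |
| $a\wedge b=0$ in (2.1) | $1$ |

For the fourth row, note that the nonholomorphic quadratic terms of a germ are determined by its $1$-jet. So two tangent germs of order one satisfy
$$v_2(z)-v_1(\lambda z)=qz^2+O(|z|^3)$$
for some $\lambda\in\mathbb C^*$ and $q\in\mathbb C^2$. Their intersection index is $2$ unless $q$ lies in the common tangent direction.

It follows that spheres with $s$ critical points of given orders have expected dimension
$$3e-1-2k+s=w+1-(k-s)\le w+1 .$$
A link adds two marked points and one incidence, so it does not change the expected dimension. Each of (a) and (b) removes a marked point, and each of (c) and (d) adds a condition. The conditions of different links are independent, since those of the $j$-th link restrict the jet at $a_j$ in terms of a jet on an earlier sphere. Hence a linked configuration has expected dimension at most its index.

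For a single exceptional sphere, the expected dimension is less than $N$ if $k>\kappa$ or $s<k$. Otherwise the sphere has a nonordinary cusp, a further branch through a cusp, two tangent branches, or three branches through one point. By the table, each of these lowers the expected dimension by at least one.

The parameter $t$ adds one real dimension, which gives $2(N-1)+1$. ∎

### 5.3. Proof of the theorems

Let $C$ be a Plücker sphere of degree $d$ with $\kappa$ cusps. Make it a Plücker $J_0$-sphere, with $J_0$ integrable near the singular points, as in Section 2.3. Join $J_0$ to $J_1=J_{\rm st}$ by a path as in Lemma 5.2.1.

Call a tuple $p\in(\mathbb P^2)^N$ of distinct points *general* if the following two conditions hold for all $t\in(0,1]$:

1. no exceptional object for $J_t$ passes through all points of $p$;
2. no Plücker $J_t$-sphere of degree $d$ with $\kappa$ cusps passes through all points of $p$ and has a cusp at one of them.

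By Lemmas 5.1.1 and 5.2.1, the tuples violating (1) lie in the images of countably many manifolds of real dimension at most $(2N-1)+2N$. By Proposition 2.3.2, the same holds for the tuples violating (2), with the bound $(2N+1)+2(N-1)$. Both numbers equal $4N-1$. Hence general tuples are dense.

Choose $N$ distinct smooth points on $C$, and a general tuple $p$ close to them. By Proposition 2.3.2, the curve $C$ deforms through Plücker $J_0$-spheres to one passing through $p$. The latter deforms to a Plücker $J_t$-sphere through $p$ for small $t>0$.

Let $\mathcal M$ be the space of all $(t,u,y_1,\dots,y_N)$, up to reparametrization, such that $t\in(0,1]$, the map $u$ is a Plücker $J_t$-sphere of degree $d$ with $\kappa$ cusps, and $u(y_l)=p_l$. By condition (2) and Proposition 2.3.2, the projection $\mathcal M\to(0,1]$ is a local diffeomorphism.

This projection is also proper. Indeed, take a sequence in $\mathcal M$ with $t_n\to t>0$. A subsequence converges to a stable map whose image contains $p$. By condition (1), this is not the image of an exceptional object. So the limit is a single Plücker sphere with $\kappa$ cusps, and the convergence is smooth after reparametrization. The marked points converge along a further subsequence.

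Thus $\mathcal M\to(0,1]$ is a finite covering, and the deformation of $C$ continues up to $t=1$. We obtain a smooth family of Plücker pseudoholomorphic spheres joining $C$ to an algebraic curve. Lemma 2.3.1 turns it into an isotopy. This proves Theorem 1.3.1.

By Proposition 3.2.1 and Lemma 2.3.1, any two algebraic Plücker spheres with the same $d$ and $\kappa$ are isotopic. Conversely, an isotopy preserves $d$ and $\kappa$. This proves Theorem 1.3.2. ∎

## References

1. D. Auroux, *Some open questions about symplectic 4-manifolds, singular plane curves, and braid group factorizations*, arXiv:math/0410119.
2. D. Auroux, S. K. Donaldson, L. Katzarkov, *Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves*, Math. Ann. **326** (2003).
3. J.-F. Barraud, *Nodal symplectic spheres in $\mathbb{CP}^2$ with positive self-intersection*, Internat. Math. Res. Notices (1999).
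4. J.-F. Barraud, *Courbes pseudo-holomorphes équisingulières en dimension 4*, Bull. Soc. Math. France **128** (2000).
5. D. Eisenbud, J. Harris, *Divisors on general curves and cuspidal rational curves*, Invent. Math. **74** (1983).
6. S. Francisco, *Symplectic isotopy for cuspidal curves*, Ph.D. thesis, MIT, 2005.
7. M. Golla, F. Kütle, *Symplectic isotopy of rational cuspidal sextics and septics*, arXiv:2008.10923.
8. M. Golla, L. Starkston, *The symplectic isotopy problem for rational cuspidal curves*, arXiv:1907.06787.
9. M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. **82** (1985).
10. J. Harris, *On the Severi problem*, Invent. Math. **84** (1986).
11. H. Hofer, V. Lizan, J.-C. Sikorav, *On genericity for holomorphic curves in four-dimensional almost-complex manifolds*, J. Geom. Anal. **7** (1997).
12. S. Ivashkovich, V. Shevchishin, *Structure of the moduli space in a neighborhood of a cusp-curve and meromorphic hulls*, Invent. Math. **136** (1999).
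13. D. McDuff, D. Salamon, *J-holomorphic curves and symplectic topology*, 2nd ed., Amer. Math. Soc., 2012.
14. B. Moishezon, *The arithmetic of braids and a statement of Chisini*, Contemp. Math. **164** (1994).
15. V. Shevchishin, *On the local Severi problem*, Internat. Math. Res. Notices (2004).
16. B. Siebert, G. Tian, *On the holomorphicity of genus two Lefschetz fibrations*, Ann. of Math. **161** (2005).
17. J.-C. Sikorav, *Dual elliptic planes*, Sémin. Congr. **9**, Soc. Math. France, 2004.
18. O. Zariski, *On the Poincaré group of rational plane curves*, Amer. J. Math. **58** (1936).
19. K. Zehmisch, *Holomorphic jets in symplectic manifolds*, J. Fixed Point Theory Appl. **17** (2015).
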